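\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathsf H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sL}{\mathsf L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
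\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\Us}{U^{\mathrm{st}}}
\newcommand{\Ur}{U^{\mathrm{rem}}}
\DeclareMathOperator{\dive}{div}

\title{Derivation of a two-velocity thick spray model\\ from rigid spheres in a Navier--Stokes gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ heavy rigid spheres moving by Newton's laws in a three-dimensional incompressible Navier--Stokes gas, with no-slip boundary conditions. The spheres fill a fixed fraction of the volume, which need not be small, and they slip through the gas with a velocity of order one. We prove that this system converges, at rate $N^{-1/3}$, to a two-velocity thick spray model of Anderson--Jackson type. The pressure force on the dispersed phase and a nonlinear drag law both come out of the proof. The microscopic dynamics involves no mollification, cut-off or noise. The spheres start near a smoothly deformed lattice and the particle Reynolds number is small but fixed. Convergence holds on any time interval on which the limit is Gevrey of order $s<2$ and predicts no contact. We also show that the linearised limit system is in general ill-posed for $s>2$.
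\end{abstract}

\noindent\textbf{MSC2020 subject classification:} 35Q30, 35B27, 35Q70, 74F10, 76T15.

\tableofcontents

\section{Introduction}

A spray is called thick when its particles occupy a non-negligible part of the volume. The two phases are then coupled through their volume fractions and a common pressure, as well as through drag. In this paper we derive such a model from the equations of motion of the gas and of each particle.

Suppose that the gas is incompressible and much lighter than the particles, and that the particles have a single velocity at each point. The model then reads
\begin{equation}\label{eq:twofluid}
\begin{cases}
\partial_t\alpha_s+\dive(\alpha_sv)=0,\qquad \dive(\alpha_sv+\alpha_fu)=0,\qquad \alpha_s+\alpha_f=1,\\
\varrho\alpha_s(\partial_tv+v\cdot\nabla v)+\alpha_s\nabla p=\mathfrak D+\varrho\alpha_sg,\\
\alpha_f\nabla p=-\mathfrak D .
\end{cases}
\end{equation}
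Here $\alpha_s$, $v$ and $\varrho$ are the volume fraction, velocity and density of the solid, $\alpha_f$ and $u$ are the volume fraction and velocity of the gas, $g$ is gravity and $\mathfrak D$ is the drag. These are the fluidised bed equations of Anderson and Jackson \cite{AJ}, without gas inertia and effective stresses. They are also a monokinetic version of the thick spray equations of Dukowicz and O'Rourke \cite{Duk,ORo}. The system is usually closed by an empirical drag law. The closure that we obtain is
\begin{equation}\label{eq:closure}
\begin{gathered}
\alpha_f(u-v)=\cJ(F,\Omega,-\nabla p),\\
(\partial_t+v\cdot\nabla)F=(\nabla v)F,\qquad \iota(\partial_t+v\cdot\nabla)\Omega=\cT(F,\Omega,-\nabla p).
\end{gathered}
\end{equation}
The matrix $F$ describes the local arrangement of the particles and $\Omega$ is their spin. The functions $\cJ$ and $\cT$ are given by a steady Navier--Stokes problem in one cell.

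The mathematical theory of thick sprays is recent. Ertzbischoff and Han-Kwan \cite{EHK} proved local well-posedness of the kinetic model under a Penrose condition, and their paper surveys the subject. Desvillettes and Mathiaud \cite{DM} formally linked the kinetic model to two-fluid equations. The known derivations of these models from particle dynamics are formal.

\medskip

Our microscopic model is the following. Let $1/\eps$ be an integer, and label $N=\eps^{-3}$ balls by $y\in\Lambda=\eps\Z^3/\Z^3$. The ball $\mathcal B_y(t)\subset\T^3=\R^3/\Z^3$ has centre $X_y(t)$ and radius $\eps a$, with $a$ fixed. We study
\begin{equation}\label{eq:micro}
\begin{cases}
\eps\kappa(\partial_tu^\eps+u^\eps\cdot\nabla u^\eps)-\eps^2\Delta u^\eps+\nabla p^\eps=0,\quad \dive u^\eps=0&\text{outside the balls},\\
u^\eps=V_y+\Omega_y\times\frac{x-X_y}{\eps}&\text{in }\overline{\mathcal B_y},\\
\dot X_y=V_y,\qquad \eps^3m\dot V_y=\int_{\partial\mathcal B_y}\Sigma^\eps n+\eps^3mg,\\
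\eps^3\iota\dot\Omega_y=\int_{\partial\mathcal B_y}\frac{x-X_y}{\eps}\times\Sigma^\eps n .
\end{cases}
\end{equation}
Here $\Sigma^\eps=\eps^2(\nabla u^\eps+(\nabla u^\eps)^T)-p^\eps I$, the normal $n$ points into the gas, $m=\frac43\pi a^3\varrho$ and $\iota=\frac25ma^2$. We impose a mean pressure drop $G\in\R^3$ by requiring $p^\eps+G\cdot x$ to be periodic. The viscosity $\eps^2$ makes the relaxation time of a ball of order one. The gas density $\eps\kappa$ keeps the particle Reynolds number of order $\kappa$. The value $\kappa=0$ gives Stokes flow.

\medskip

Rigorous work on the derivation of spray equations has concentrated on thin sprays. Flandoli, Leocata and Ricci \cite{FLR} obtained the Vlasov--Fokker--Planck--Navier--Stokes system from particles coupled to the fluid by a prescribed, mollified Stokes drag. Gouden\`ege, Olivera, Planas and Richard \cite{GOPR} gave rates for this limit in dimensions two and three and allowed the noise to vanish. Their paper is our starting point. For no-slip spheres, the Brinkman force was derived in \cite{DGR} when the motion is prescribed. Freely moving inertial spheres in Stokes flow were treated by H\"ofer and Schubert \cite{HS} and by H\"ofer, Mecherbet and Schubert \cite{HMS}. The last work is the closest to ours. It derives the monokinetic Vlasov--Stokes system for short times, at volume fraction of order $N^{-2}$. In a Navier--Stokes fluid, clouds of balls that are too small to affect the limit are studied in \cite{BFRZ}.

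At fixed volume fraction, Darcy's law for immobile obstacles goes back to Tartar \cite{Tar}, and a nonlinear law with inertia was derived in \cite{MPM}. Wiedemann and Peter \cite{WP1,WP2} allow the pores to evolve in a prescribed way. A bubbly flow model with moving inclusions is derived in one dimension in \cite{HMSe}.

To our knowledge, the present paper gives the first rigorous derivation of a two-velocity model from particles that move freely in a viscous fluid at fixed volume fraction.

\medskip

\noindent\textbf{Main result.} Let $Y(t,y)$ be the particle flow of a solution of \eqref{eq:twofluid}--\eqref{eq:closure} on $[0,T]$. Assume that it is Gevrey of order $s<2$ and predicts no contact. Let $\kappa$ be small, independently of $N$, and start the balls at the points $Y(0,y)$ with the corresponding velocities and spins. Then, for large $N$, system \eqref{eq:micro} has a unique strong solution on $[0,T]$, and
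\[
\sup_{t\le T}\max_{y\in\Lambda}\big(|X_y-Y|+|V_y-\partial_tY|+|\Omega_y-\Omega|\big)\le CN^{-1/3}.
\]
See Theorem~\ref{th:part} for the precise statement and Theorem~\ref{th:gas} for the gas. The volume fraction, the deformation and the time $T$ need not be small. The result does not cover disordered configurations or a spread of particle velocities at a point, so it does not derive the full kinetic thick spray equation.

Two difficulties are absent from the thin regime. First, the force on a ball changes by order one when its neighbours move by order $\eps$. The microstructure must therefore be tracked on a scale finer than $\eps$. Second, this microstructure is unstable, as Crowley \cite{Cro} observed for sedimenting arrays: perturbations of frequency $k$ can grow like $e^{ct|k|^{1/2}}$. We show that the hydrodynamic force loses only one discrete derivative of the positions, uniformly in $\eps$ and in Gevrey norms. Newton's law is of second order, so this loss can be absorbed on any time interval when $s<2$.

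The proof uses several known tools. These are periodic unfolding \cite{CDG}, the Piola transform to a fixed domain as in \cite{Tak,WP1}, conjugation by exponential weights in the manner of Combes and Thomas \cite{CT}, and time-dependent Gevrey weights \cite{FT}. Caflisch and Lowengrub \cite{CL} used discrete analytic norms to justify a particle approximation of an ill-posed equation, in the case of vortex sheets.

\paragraph{Organisation of the paper.} Section~\ref{sec:main} states the assumptions and results. Sections~\ref{sec:limit} and~\ref{sec:micro} rewrite the limit system and the particle system on the same reference cell, where their steady parts differ by a projection. Section~\ref{sec:est} estimates the gas velocity through an auxiliary steady problem. The main results are proved in Section~\ref{sec:proofs}. Local well-posedness of \eqref{eq:micro} is proved in Appendix~\ref{app}.

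\section{Notations and main results}\label{sec:main}

\subsection{Notations and definitions}

We write $B_r$ for the ball of radius $r$ centred at the origin.

\paragraph{Gevrey functions.} A function $f$ on $\T^3$ with values in a Banach space belongs to $\mathcal G^s_M$ if $\|\partial^\beta f\|_\infty\le M^{1+|\beta|}(\beta!)^s$ for every multi-index $\beta$. Its Fourier coefficients are then bounded by $Ce^{-c|k|^{1/s}}$. Derivatives and products of such functions are again Gevrey. So is $h(f)$, if $h$ is holomorphic and bounded by $1$ on a fixed complex neighbourhood of the range of $f$. In each case the new constant depends only on the bounds involved.

\paragraph{The cell problem.} The lattices without contact are described by
\[
\mathcal A=\{F\in\R^{3\times3}:\ \det F>0,\ |Fj|>2a\text{ for all }j\in\Z^3\setminus\{0\}\}.
\]
Let $F\in\mathcal A$, $J=\det F$ and $\Omega,E\in\R^3$. We look for $w\in H^1(\R^3/F\Z^3)$ and a periodic $\Pi$ such that
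\begin{equation}\label{eq:cell}
\kappa\,w\cdot\nabla w-\Delta w+\nabla\Pi=E,\quad\dive w=0\ \text{ outside }B_a,\qquad w=\Omega\times x\ \text{ in }B_a .
\end{equation}
For small $\kappa$ the solution is unique (Lemma~\ref{lem:cell}). We set
\[
\cJ(F,\Omega,E)=\frac1J\int_{\R^3/F\Z^3}w,\qquad \cT(F,\Omega,E)=\int_{\partial B_a}x\times(\nabla w+\nabla w^T-\Pi I)n .
\]
For $\kappa=0$ one has $\cJ=\mathsf K(F)E$, where $\mathsf K(F)$ is the permeability of the lattice. The drag is then $\mathfrak D=\alpha_f^2\mathsf K^{-1}(u-v)$.

\begin{definition}
Let $Y(t,y)-y$, $\Omega(t,y)$ and $p(t,x)+G\cdot x$ be periodic, with $F=\nabla_yY\in\mathcal A$. Put $E=-(\nabla p)\circ Y$. We call $(Y,\Omega,p)$ a solution of the limit system if
\begin{equation}\label{eq:limit}
\begin{gathered}
m\partial_t^2Y=JE+mg,\qquad\iota\partial_t\Omega=\cT(F,\Omega,E),\\
\dive_y\big(JF^{-1}(\partial_tY+\cJ(F,\Omega,E))\big)=0.
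\end{gathered}
\end{equation}
\end{definition}

The map $Y(t,\cdot)$ is a proper local diffeomorphism of $\R^3$, hence a diffeomorphism. Define
\[
\alpha_s\circ Y=|B_a|/J,\qquad v\circ Y=\partial_tY,\qquad(\alpha_f(u-v))\circ Y=\cJ .
\]
With these definitions, \eqref{eq:limit} is the Lagrangian form of \eqref{eq:twofluid}--\eqref{eq:closure}.

\subsection{Main results}

\paragraph{Hypotheses.} Fix $s\in[1,2)$, a compact set $\cK\subset\mathcal A$ and $M,T>0$. Unless stated otherwise, constants depend only on $s,\cK,M,T,a,\varrho,g,G$. This includes the constants implied by $\lesssim$. In particular they do not depend on $\eps$ or $\kappa$.

\begin{assumption}\label{A}
$(Y,\Omega,p)$ solves \eqref{eq:limit} on $[0,T]$, and $F$ takes values in $\cK$. The functions $Y-y$, $\partial_tY$, $\Omega$ and $E$ are continuous and belong to $\mathcal G^s_M$ at each time.
\end{assumption}

\begin{assumption}\label{B}
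For every $y\in\Lambda$,
\[
|X_y(0)-Y(0,y)|+|V_y(0)-\partial_tY(0,y)|+|\Omega_y(0)-\Omega(0,y)|\le\exp(-\eps^{-1/s}).
\]
If $\kappa>0$, then $u^\eps(0)$ minimises $\int|\nabla u|^2$ among the divergence-free fields that have the prescribed rigid motions in the balls.
\end{assumption}

For instance, the gas and the balls may start at rest and be set in motion by $g$ and $G$.

We call a solution of \eqref{eq:micro} \emph{strong} if the closed balls stay disjoint, $V_y,\Omega_y\in H^1(0,T)$, $u^\eps\in C([0,T];H^1(\T^3))$, and $\partial_tu^\eps$ and $\nabla^2u^\eps$ are square integrable over the space-time region occupied by the gas.

\begin{theorem}\label{th:part}
There are $\kappa_0,\eps_0,C>0$ with the following property. Let $\kappa\in[0,\kappa_0]$ and $\eps\le\eps_0$, and let Assumptions~\ref{A} and~\ref{B} hold. Then \eqref{eq:micro} has a unique strong solution on $[0,T]$. For all $t\le T$ and $y\in\Lambda$,
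\[
|X_y(t)-Y(t,y)|+|V_y(t)-\partial_tY(t,y)|+|\Omega_y(t)-\Omega(t,y)|\le C\eps .
\]
\end{theorem}

In particular the empirical measure $\frac1N\sum_y\delta_{(X_y,V_y)}$ is within $C\eps$ of $|B_a|^{-1}\alpha_s\,dx\otimes\delta_{v(t,x)}$ in the $\infty$-Wasserstein distance. The gas converges at the same rate after an initial layer.

\begin{theorem}\label{th:gas}
In the setting of Theorem~\ref{th:part}, there are $a'>a$ and $c>0$ such that the following holds. Let $\delta(t)=\eps+e^{-ct/(\kappa\eps)}$, or $\delta(t)=\eps$ if $\kappa=0$. For every Lipschitz field $\varphi$ on $\T^3$ and every $t\le T$,
\[
\Big|\int_{\T^3\setminus\bigcup_y\mathcal B_y}u^\eps\cdot\varphi-\int_{\T^3}\alpha_fu\cdot\varphi\Big|\le C\delta(t)\|\varphi\|_{W^{1,\infty}} .
\]
Moreover, if $w_{t,y}$ solves \eqref{eq:cell} with data $(F,\Omega,E)(t,y)$, then
\[
\max_{y\in\Lambda}\big\|u^\eps(t,X_y(t)+\eps\,\cdot)-\partial_tY(t,y)-w_{t,y}\big\|_{H^1(B_{a'})}\le C\delta(t).
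\]
\end{theorem}

Assumption~\ref{A} holds for some time for all Gevrey data, with bounds that are uniform in $\kappa$.

\begin{proposition}\label{prop:exist}
Let $Y^\circ-y$, $V^\circ$ and $\Omega^\circ$ be Gevrey of order $s<2$, with $\nabla Y^\circ\in\mathcal A$ everywhere. There are $T,M,\cK$ and $\kappa_1>0$ such that, for each $\kappa\in[0,\kappa_1]$, system \eqref{eq:limit} has a solution with these initial data that satisfies Assumption~\ref{A}.
\end{proposition}

The last result explains the restriction on $s$.

\begin{proposition}\label{prop:unstable}
Let $\kappa=0$ and $G=-mg\ne0$, so that $Y=y$, $\Omega=0$, $E=G$ is a steady solution of \eqref{eq:limit}. For every $a$ outside a discrete subset of $(0,\frac12)$, the linearisation at this solution has plane waves $e^{\lambda_kt+2\pi ik\cdot y}$ with $\operatorname{Re}\lambda_k\ge c|k|^{1/2}$ along a sequence $|k|\to\infty$. It is therefore ill-posed in Sobolev spaces and in every Gevrey class of order $s>2$.
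\end{proposition}

\section{Preliminary results on the limit system}\label{sec:limit}

\subsection{The reference cell}

Fix $\chi\in C_c^\infty((-1,1)^3)$ with $\chi\ge0$, $\chi=1$ on $B_{1/4}$ and $\sum_{j\in\Z^3}\chi(\cdot-j)=1$. Let $R(F)=(FF^T)^{-1/2}F$ be the rotation in the polar decomposition of $F$. Choose $a<a'<a''$ such that $|Fj|>2a''$ for all $F\in\cK$ and $j\ne0$. Choose $\lambda>\max(4a',\max_\cK\|F\|)$, and put $r=a/\lambda$ and $r'=a'/\lambda$.

\begin{lemma}\label{lem:theta}
There are $C^3$ diffeomorphisms $\Theta_F$ of $\R^3$, for $F\in\cK$, with positive Jacobian and
\[
\Theta_F(z+j)=\Theta_F(z)+Fj\quad(j\in\Z^3),\qquad\Theta_F(z)=\lambda R(F)z\quad(|z|\le r').
\]
The map $F\mapsto\Theta_F\in C^3_{\rm loc}$ extends holomorphically to a neighbourhood of $\cK$.
\end{lemma}

\begin{proof}
The matrix $\Gamma=\log(\lambda(FF^T)^{-1/2})$ is symmetric and positive definite. Let $\zeta$ be smooth, equal to $1$ on $[0,a']$ and supported in $[0,a'')$. Let $h_F$ be the time-one flow of the vector field $\sum_j\zeta(|x-Fj|)\Gamma(x-Fj)$.

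If $|z|\le r'$, then $|e^{\tau\Gamma}Fz|$ increases for $\tau\in[0,1]$, and its final value is $|\lambda R(F)z|\le a'$. So $\Theta^0_F(z)=h_F(Fz)$ has all the required properties except analyticity in $F$. The difference
\[
\Theta_F^0(z)-Fz-\sum_j\chi(z-j)(\lambda R(F)-F)(z-j)
\]
is a continuous function of $F\in\cK$, with values in the Banach space of periodic $C^3$ fields that vanish on $B_{r'}$. Replace it by a uniformly close polynomial in $F$ with coefficients in this space. The Jacobian stays positive, so the new map is a proper local diffeomorphism, hence a diffeomorphism.
\end{proof}

Let $Q=(-\frac12,\frac12)^3$ and $Q^f=Q\setminus\overline{B_r}$. We describe a cell by the finite family $q=(d_j,F_j)_{j\in\{-1,0,1\}^3}$, where $d_j\in\R^3$ and $d_0=0$. We set
\[
\psi_q(z)=\sum_j\chi(z-j)\big(d_j+\Theta_{F_j}(z-j)\big),\qquad z\in\overline Q .
\]
For $q[F]=(Fj,F)_j$ we have $\psi_{q[F]}=\Theta_F$. Fix a small complex neighbourhood $\cO$ of $q[\cK]$. For real $q\in\cO$, the map $\psi_q$ is a diffeomorphism onto $Q_q=\psi_q(Q)$ with uniform bounds, and it equals $\lambda R(F_0)z$ on $B_{r'}$. Put $Q_q^f=Q_q\setminus\overline{B_a}$. The Piola transform
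\[
\cP_qU=\Big(\frac{\nabla\psi_q\,U}{\det\nabla\psi_q}\Big)\circ\psi_q^{-1}
\]
preserves divergence-free fields.

Let $\sH^0=L^2(Q^f)$, $\sH^1=H^1(Q)$ and $\sH^2=H^2(Q^f)$. We write $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ for the scalar products of $\sH^0$ and $\sH^1$. Linear forms on $\sH^1$, including those defined by elements of $\sH^0$, are identified with their Riesz representatives. With $u=\cP_qU$, $u'=\cP_qU'$ and $\varphi=\cP_q\Phi$, define
\begin{align*}
\langle\sA_qU,\Phi\rangle&=\int_{Q_q}\nabla u:\nabla\varphi,&(\sS_qU,\Phi)&=-\int_{Q_q^f}\Delta u\cdot\varphi,\\
\langle\sG_q,\Phi\rangle&=\int_{Q_q}G\cdot\varphi,&(\sM_qU,\Phi)&=\int_{Q^f_q}u\cdot\varphi,\\
\langle\sN_q(V,U,U'),\Phi\rangle&=\int_{Q_q^f}\big((u-V)\cdot\nabla u'\big)\cdot\varphi,&(\sC_q[q']U,\Phi)&=\int_{Q_q^f}\partial_h(\cP_{q+hq'}U)\big|_{h=0}\cdot\varphi .
\end{align*}
The operators $\sS_q:\sH^2\to\sH^0$ and $\sC_q[q']:\sH^1\to\sH^0$ are bounded. The map $\sN_q$ is bilinear in $((V,U),U')$ and bounded for $U,U'\in\sH^1$. By the Sobolev embeddings it is also bounded with values in $\sH^0$ when one of $U,U'$ is measured in $\sH^2$. By Poincar\'e's inequality there is $c_0>0$ such that, for real $q\in\cO$,
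\begin{equation}\label{eq:coer}
(\sM_qU,U)\ge c_0\|U\|_{\sH^0}^2,\qquad\langle\sA_qU,U\rangle\ge c_0\|U\|^2_{\sH^1}\ \text{ if }U=0\text{ on }B_r .
\end{equation}

Next we lift a rigid motion $b=(V,\Omega)$. Let $\zeta_0$ be smooth, equal to $1$ on $[0,a]$ and supported in $[0,a')$. Put
\[
\ell(b)=\operatorname{curl}\big(\tfrac12\zeta_0(|x|)(V\times x-|x|^2\Omega)\big).
\]
This field is divergence free, has mean zero and equals $V+\Omega\times x$ on $B_a$. With $R=R(F_0)$, its pull-back is
\[
\sL_qb=\cP_q^{-1}\ell(b)=\lambda^2\ell(R^TV,R^T\Omega)(\lambda\,\cdot).
\]

Written as integrals over $Q$, the forms above have coefficients that are polynomials in $1/\det\nabla\psi_q$ and in derivatives of $\psi_q$. After shrinking $\cO$, the maps $\sA,\sS,\sG,\sM,\sN,\sC,\sL$ are therefore bounded holomorphic functions on $\cO$. Finally we set
\[
\cR(q,b,U)=\sA_qU+\kappa\sN_q(V,U,U)-\sG_q,\qquad\mu=\operatorname{diag}(mI,\iota I),\qquad\gamma=(g,0).
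\]

\subsection{The limit system on the reference cell}

For $\xi\in\R^3$, consider the divergence-free fields $U\in H^1_{\rm loc}(\R^3;\mathbb C^3)$ that vanish on $B_r$ and satisfy $U(z+j)=e^{2\pi i\xi\cdot j}U(z)$ for $j\in\Z^3$. Their restrictions to $Q$ form a closed subspace $H_\xi\subset\sH^1$. For $k\in\Z^3$, let $P_0(k)$ be the orthogonal projection of $\sH^1$ onto
\[
\Big\{U\in H_0:\ k\cdot\int_QU=0\Big\}.
\]
We denote by $P_0$ the corresponding Fourier multiplier on functions $\T^3\to\sH^1$. The field $\Phi_e=e-\ell(e,0)(\lambda\,\cdot)$ belongs to $H_0$ and has mean $e$.

\begin{lemma}\label{lem:cell}
Let $F\in\cK$ and $|\Omega|,|E|\le M$, and let $\kappa$ be small. Then \eqref{eq:cell} has a unique solution $w$. The field $\cP_{q[F]}^{-1}w\in\sH^1$ is holomorphic in $(F,\Omega,E)$ and bounded on a neighbourhood of this set of parameters, uniformly in $\kappa$.
\end{lemma}

\begin{proof}
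Write $q=q[F]$ and $\cP_q^{-1}w=\sL_q(0,\Omega)+U_0$ with $U_0\in H_0$. By \eqref{eq:coer}, the linear part of the equation for $U_0$ is invertible, also for complex $F$ near $\cK$. For small $\kappa$, Picard iteration converges uniformly, which gives existence and analyticity.

Let $w'$ be another solution and $d=w'-w$. Then $\|\nabla d\|_2^2=-\kappa\int(d\cdot\nabla w)\cdot d\le C\kappa\|\nabla d\|_2^2$, so $d=0$.
\end{proof}

\begin{lemma}\label{lem:ident}
Let $Y-y$ be periodic and $C^1$, with $F=\nabla Y\in\mathcal A$. Let $q=(Fj,F_*)_j$ be real, continuous and $\cO$-valued, for some matrix field $F_*$. Let $b=(V,\Omega)$ and $U_0$ be real and continuous on $\T^3$, and put $U=\sL_qb+U_0$. The following are equivalent.
\begin{itemize}
\item[(i)] $P_0U_0=U_0$ and $P_0\cR(q,b,U)=0$.
\item[(ii)] There is $p$, with $p+G\cdot x$ periodic, such that $w=\cP_qU-V$ solves \eqref{eq:cell} at each $y$ with $E=-(\nabla p)\circ Y$, and $\dive_y(JF^{-1}(V+\cJ))=0$.
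\end{itemize}
In that case $-\sL_q^*\cR(q,b,U)=(JE,\cT)$.
\end{lemma}

\begin{proof}
The map $\psi_q$ extends to a diffeomorphism of $\R^3$ such that $\psi_q-Fz$ is periodic. Hence $\cP_q$ maps $H_0$ onto the space of test fields for \eqref{eq:cell}. For periodic divergence-free $\Phi$ we have
\begin{equation}\label{eq:mean}
\int_{Q_q}\cP_q\Phi=\int_Q\nabla\psi_q\,\Phi=F\int_Q\Phi .
\end{equation}

The identity $P_0U_0=U_0$ says that $U_0(y)\in H_0$ and $\dive_y\int_QU_0=0$. By \eqref{eq:mean}, $\int_QU_0=JF^{-1}(V+\cJ)$.

The identity $P_0\cR=0$ says that the $k$-th Fourier coefficient of $\cR$, restricted to $H_0$, is a multiple of $\Phi\mapsto k\cdot\int_Q\Phi$. Equivalently, there is a periodic $\pi_0$ such that $\langle\cR(y),\Phi\rangle=-\nabla\pi_0(y)\cdot\int_Q\Phi$ for all $\Phi\in H_0$. By \eqref{eq:mean}, this is the weak form of \eqref{eq:cell} with $E=G-F^{-T}\nabla\pi_0$. The equivalence follows with $p=\pi_0\circ Y^{-1}-G\cdot x$.

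To compute the force, test \eqref{eq:cell} with $\ell(e,0)-e$. We have $\int\ell(e,0)=0$, and $\int_{Q_q^f}w\cdot\nabla w=0$ because $w\cdot n=0$ on $\partial B_a$. This gives $\langle\cR,\sL_q(e,0)\rangle=-JE\cdot e$. For the torque, multiply \eqref{eq:cell} by $\ell(0,e)$, which has mean zero on $Q^f_q$. Integration by parts gives $\langle\cR,\sL_q(0,e)\rangle=-\cT\cdot e$.
\end{proof}

For the solution in Assumption~\ref{A} we set
\begin{gather*}
\bar q=q[F],\qquad\bar b=(\partial_tY,\Omega),\qquad\bar U=\cP_{\bar q}^{-1}(\partial_tY+w_{t,y}),\\
\bar U_0=\bar U-\sL_{\bar q}\bar b,\qquad\bar\cR=\cR(\bar q,\bar b,\bar U).
\end{gather*}
Lemma~\ref{lem:ident} gives
\begin{equation}\label{eq:limitcell}
P_0\bar U_0=\bar U_0,\qquad P_0\bar\cR=0,\qquad\mu(\partial_t\bar b-\gamma)=-\sL_{\bar q}^*\bar\cR .
\end{equation}
By Lemma~\ref{lem:cell}, all these functions are Gevrey of order $s$ in $y$, uniformly in $t$ and $\kappa$. The same holds for $\partial_t\bar b$ and $\partial_tF$.

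\section{Preliminary results on the fluid-particle system}\label{sec:micro}

\subsection{Unfolding}

Lift the centres to $\R^3$ in such a way that $X_y-y$ is periodic. For $y\in\Lambda$ put
\[
q(t,y)=\Big(\frac{X_{y+\eps j}(t)-X_y(t)}\eps,\ F(t,y+\eps j)\Big)_j,\qquad b(t,y)=(V_y(t),\Omega_y(t)).
\]
Assume that $q$ takes values in $\cO$. The map
\[
\Psi(\xi)=\sum_{y\in\eps\Z^3}\chi\Big(\frac{\xi-y}\eps\Big)\Big(X_y+\eps\Theta_{F(t,y)}\Big(\frac{\xi-y}{\eps}\Big)\Big)
\]
satisfies $\Psi(y+\eps z)=X_y+\eps\psi_{q(y)}(z)$ for $z\in Q$. Its Jacobian is positive and $\Psi-\xi$ is periodic, so it is a $C^3$ diffeomorphism of $\T^3$. It maps $y+\eps B_{r'}$ onto $X_y+\eps B_{a'}$. In particular the centres are at least $2\eps a'$ apart.

Define $U(t,y)\in\sH^1$ by
\[
u^\eps(t,X_y+\eps x)=(\cP_{q(y)}U(t,y))(x),\qquad x\in Q_{q(y)},
\]
and put $U_0=U-\sL_qb$. The glued field $y+\eps z\mapsto U(y)(z)$ is the Piola pull-back of $u^\eps$ by $\Psi$.

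Let $\mathcal H_\eps$ be the space of maps $\Lambda\to\sH^1$ whose glued field belongs to $H^1(\T^3)$, is divergence free and vanishes on the balls $y+\eps B_r$. Expand $\Phi(y)=\sum_k\hat\Phi(k)e^{2\pi ik\cdot y}$, where $k\in\Z^3/\eps^{-1}\Z^3$. Then $\Phi\in\mathcal H_\eps$ if and only if $\hat\Phi(k)\in H_{\eps k}$ for every $k$. So the orthogonal projection $P_\eps$ onto $\mathcal H_\eps$ is a Fourier multiplier, and $P_\eps(k)$ is the projection onto $H_{\eps k}$.

Let $\varphi$ be divergence free and rigid in each ball, with velocities $b'(y)$. The weak form of \eqref{eq:micro} is
\[
\eps\kappa\int_{\rm gas}(\partial_tu^\eps+u^\eps\cdot\nabla u^\eps)\cdot\varphi+\eps^2\int_{\T^3}\nabla u^\eps:\nabla\varphi+\eps^3\sum_y\mu(\dot b-\gamma)\cdot b'=\int_{\T^3}G\cdot\varphi .
\]
The pull-backs of these test fields are the fields $\sL_qb'+\Phi$ with $\Phi\in\mathcal H_\eps$. By the chain rule, \eqref{eq:micro} is therefore equivalent to $\dot X=V$ together with
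\begin{equation}\label{eq:microcell}
\begin{gathered}
P_\eps U_0=U_0,\qquad P_\eps\big(\cR(q,b,U)+\kappa\mathcal I\big)=0,\\
\mu(\dot b-\gamma)=-\sL_q^*\big(\cR(q,b,U)+\kappa\mathcal I\big),
\end{gathered}
\end{equation}
where $\mathcal I=\sM_q\eps\dot U+\sC_q[\eps\dot q]U$. The next lemma compares the projections in \eqref{eq:limitcell} and \eqref{eq:microcell}. It is the only homogenisation estimate that we need.

\begin{lemma}\label{lem:gap}
For all $k\in\Z^3$, $\|P_\eps(k)-P_0(k)\|\lesssim\eps|k|$.
\end{lemma}

\begin{proof}
We may assume that $\xi=2\pi\eps k$ is small and nonzero. It is enough to show that each unit vector of either range lies within $C|\xi|$ of the other range. Let $e=k/|k|$. Let $\mathfrak B$ be Bogovski\u\i's right inverse of the divergence, from the mean-zero functions in $L^2(Q^f)$ to $H_0^1(Q^f)$ \cite[Section III.3]{Gal}.

Let $U\in H_0$ with $e\cdot\int U=0$. Then
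\[
\int_Q\dive(e^{i\xi\cdot z}U)=O(|\xi|^2),\qquad\int_Q\dive(e^{i\xi\cdot z}\Phi_e)=i|\xi|+O(|\xi|^2).
\]
So there is $c=O(|\xi|)$ such that the divergence of $U_1=e^{i\xi\cdot z}(U-c\Phi_e)$ has mean zero. This divergence is $O(|\xi|)$ in $L^2$. Hence $U_1-\mathfrak B\dive U_1\in H_{\eps k}$ lies within $C|\xi|$ of $U$.

Conversely, let $U\in H_{\eps k}$. The field $U_1=e^{-i\xi\cdot z}U$ is periodic and $\dive U_1=-i\xi\cdot U_1$. Integrating over $Q$ gives $e\cdot\int U_1=0$. Put $U_2=U_1-\mathfrak B\dive U_1\in H_0$. Then $U_2-(e\cdot\int U_2)\Phi_e$ is in the range of $P_0(k)$ and lies within $C|\xi|$ of $U$.
\end{proof}

We also need a uniform elliptic estimate. From now on, $\|\cdot\|_{L^2}$ denotes the mean-square norm in $y$. Let $U\in\mathcal H_\eps$ and $h:\Lambda\to\sH^0$ satisfy $\sum_y\langle\sA_qU,\Phi\rangle=\sum_y(h,\Phi)$ for all $\Phi\in\mathcal H_\eps$. Then the glued field of $U$ is $H^2$ outside the balls, and
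\begin{equation}\label{eq:H2}
\|U\|_{L^2(\sH^2)}\le C_0\|h\|_{L^2(\sH^0)},
\end{equation}
where $C_0$ depends only on $a$ and $\cK$. Indeed, \eqref{eq:coer} gives the bound in $\sH^1$. In physical variables dilated by $1/\eps$, the equation is the Stokes system outside balls of radius $a$ whose centres are at least $2a'$ apart. The local interior and boundary estimates \cite[Chapter IV]{Gal} bound the $H^2$ norm on a set of unit size by the $L^2$ norm of the force and the $H^1$ norm of the velocity on a slightly larger set. Summing these estimates gives \eqref{eq:H2}.

If the glued field of $U$ is $H^2$ outside the balls, integration by parts gives $\sum_y\langle\sA_qU,\Phi\rangle=\sum_y(\sS_qU,\Phi)$ for $\Phi\in\mathcal H_\eps$.

\subsection{Weighted norms}

In this subsection and in Proposition~\ref{prop:steady} we allow $\eps=0$. This means that $\Lambda$ is replaced by $\T^3$ and that $k\in\Z^3$. For $\eps>0$, $|k|$ is the length of the shortest representative of $k$. In both cases $|k+l|\le|k|+|l|$.

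For $0<\eta\le1/(2T+2)$ and $\tau\in[0,T+1]$, define
\[
\omega_\tau(k)=(1+\eta|k|)^2\exp\big(\eta(T+1-\tau)|k|^{1/s}\big),\qquad\|f\|_\tau^2=\sum_k\omega_\tau(k)^2\|\hat f(k)\|^2 .
\]
Velocity fields are measured in $\sH^1$ unless we write $\|f\|_{\tau,\sH^0}$ or $\|f\|_{\tau,\sH^2}$. We also use $\omega_\tau$ and $|k|$ to denote the corresponding Fourier multipliers.

The norms decrease with $\tau$, and $\omega_\tau(k+l)\le\omega_\tau(k)\omega_\tau(l)$. Since $\sum_{\Z^3}(1+\eta|k|)^{-4}<\infty$, the Cauchy--Schwarz and Young inequalities give
\begin{equation}\label{eq:alg}
\sup_y\|f(y)\|\le C_\eta\|f\|_\tau,\qquad\|fh\|_\tau\le C_\eta\|f\|_\tau\|h\|_\tau
\end{equation}
for any bilinear product of norm at most one. The constant does not depend on $\eps$ or $\tau$.

For $f$ defined on $\T^3$, each discrete Fourier coefficient of $f|_\Lambda$ is the sum of the coefficients of $f$ over a residue class. The weight increases with $|k|$, so
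\begin{equation}\label{eq:alias}
\|f|_\Lambda\|_\tau\le\sum_{k\in\Z^3}\omega_0(k)\|\hat f(k)\| .
\end{equation}
We take $\eta$ so small that $\sum_{\Z^3}(1+|k|)^2\omega_0(k)\|\hat f(k)\|\lesssim1$ for the Gevrey functions of Section~\ref{sec:limit}.

\begin{lemma}\label{lem:comp}
Let $\bar q=q[F]$, where $F:\T^3\to\cK$ is Gevrey of order $s$, and let $\vartheta>0$. Take $\eta$ small and then $\rho$ small, depending only on $\vartheta$, $a$, $\cK$ and the Gevrey bound of $F$. Let $q,q'$ be real with $\|q-\bar q\|_\tau\le\rho$ and $\|q'-\bar q\|_\tau\le\rho$. Then $q$ and $q'$ take values in a fixed compact subset of $\cO$. For each $\mathsf h\in\{\sA,\sS,\sG,\sM,\sN,\sC,\sL\}$,
\begin{equation}\label{eq:lip}
\|\mathsf h_q\|_\tau\le C,\qquad\|\mathsf h_q-\mathsf h_{q'}\|_\tau\le C\|q-q'\|_\tau .
\end{equation}
For $\mathsf h\in\{\sA,\sS,\sM\}$, with the norms of the spaces between which $\mathsf h$ acts,
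\begin{equation}\label{eq:comm}
\|[\omega_\tau,\mathsf h_q]f\|_{L^2}\le\vartheta\|f\|_\tau .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:alg}. Expand $\mathsf h_q=\sum_\beta\mathsf h^\beta(\bar q)(q-\bar q)^\beta$. By Cauchy's inequalities and composition in Gevrey classes, the Fourier coefficients of $\mathsf h^\beta(\bar q)$ are bounded by $C^{1+|\beta|}e^{-c|l|^{1/s}}$. For small $\eta$ we deduce $\|\mathsf h^\beta(\bar q)\|_\tau\le C^{1+|\beta|}$. For small $\rho$, \eqref{eq:lip} now follows from \eqref{eq:alg}.

Submultiplicativity gives $|\omega_\tau(k)/\omega_\tau(k-l)-1|\le\omega_0(l)-1$. Therefore
\[
\|[\omega_\tau,\mathsf h_{\bar q}]f\|_{L^2}\le C\|f\|_\tau\sum_{l\in\Z^3}(\omega_0(l)-1)e^{-c|l|^{1/s}} .
\]
The sum tends to zero with $\eta$, so this is at most $\frac\vartheta2\|f\|_\tau$ for small $\eta$. By \eqref{eq:alg} and \eqref{eq:lip}, the commutator with $\mathsf h_q-\mathsf h_{\bar q}$ is at most $C_\eta\rho\|f\|_\tau$. We choose $\rho$ so that $C_\eta\rho\le\vartheta/2$.
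\end{proof}

We fix $\vartheta\le c_0/2$, small in terms of $c_0$ and $C_0$ as required in the proof of Proposition~\ref{prop:rem}. This fixes $\eta$ and $\rho$.

\section{Quantitative estimation of the gas velocity}\label{sec:est}

\subsection{The auxiliary steady problem}

\begin{proposition}\label{prop:steady}
Let $\eps\ge0$ and $M_1>0$, and let $\bar q$ be as in Lemma~\ref{lem:comp}. Take $K_1$ large and then $\kappa$ small, independently of $\eps$ and $\tau$. Let $q,b$ be real with $\|q-\bar q\|_\tau\le\rho$ and $\|b\|_\tau\le M_1$. Then there is a unique $U=\mathcal U_\eps(q,b)$ of the form $\sL_qb+U_0$ such that
\[
P_\eps U_0=U_0,\qquad P_\eps\cR(q,b,U)=0,\qquad\|U_0\|_\tau\le K_1 .
\]
Let $(q',b')$ satisfy the same bounds, and let $U'=\sL_{q'}b'+U_0'$ be any field with $\|U_0'\|_\tau\le K_1$. Then
\begin{equation}\label{eq:stab}
\|U-U'\|_\tau\lesssim\|q-q'\|_\tau+\|b-b'\|_\tau+\|(1-P_\eps)U_0'\|_\tau+\|P_\eps\cR(q',b',U')\|_\tau .
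\end{equation}
\end{proposition}

\begin{proof}
If $P_\eps\Phi=\Phi$, then the values of $\omega_\tau\Phi$ vanish on $B_r$. By \eqref{eq:coer} and \eqref{eq:comm},
\[
\langle\omega_\tau\sA_q\Phi,\omega_\tau\Phi\rangle_{L^2}\ge\tfrac{c_0}2\|\Phi\|_\tau^2 .
\]
By the Lax--Milgram theorem, $P_\eps\sA_q$ is invertible on the range of $P_\eps$ in the weighted space. Its inverse has norm at most $2/c_0$. The problem becomes
\[
U_0=(P_\eps\sA_q)^{-1}P_\eps\big(\sG_q-\sA_q\sL_qb-\kappa\sN_q(V,U,U)\big).
\]
By \eqref{eq:alg} and \eqref{eq:lip}, the right side is a contraction of the ball of radius $K_1$ if $K_1$ is large and $\kappa$ is small.

For \eqref{eq:stab}, put $\Phi=U_0-P_\eps U_0'$, and let $d$ be the right side of \eqref{eq:stab}. Then $U-U'=\Phi+O(d)$. Subtracting the two residuals gives $\|P_\eps\sA_q\Phi\|_\tau\lesssim d+\kappa\|\Phi\|_\tau$. Hence $\|\Phi\|_\tau\lesssim d$ for small $\kappa$.
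\end{proof}

By uniqueness for $\tau=T+1$, the field $\mathcal U_\eps(q,b)$ does not depend on the choice of $\tau$ or $\bar q$.

We return to the particle system and restrict all barred quantities to $\Lambda$. Put
\[
Z(t,y)=X_y(t)-Y(t,y),\qquad f=\partial_t(b-\bar b),\qquad\Us=\mathcal U_\eps(q,b),\qquad\Ur=U-\Us\in\mathcal H_\eps .
\]
We take $M_1\ge1+\sup_t\|\bar b(t)\|_0$ and $K_1\ge\sup_t\|\bar U_0(t)\|_0$. The symbol of a difference quotient is $(e^{2\pi i\eps k\cdot j}-1)/\eps$. It is $O(|k|)$, and it differs from $2\pi ik\cdot j$ by $O(\eps|k|^2)$. With \eqref{eq:alias}, this gives
\begin{equation}\label{eq:q}
\|q-\bar q\|_\tau\lesssim\eps+\||k|Z\|_\tau,\qquad\|\eps\dot q\|_\tau\lesssim\eps+\|b-\bar b\|_\tau .
\end{equation}
The projection $P_\eps(k)$ depends only on the residue class of $k$. Hence \eqref{eq:limitcell}, \eqref{eq:alias} and Lemma~\ref{lem:gap} give
\[
\|(1-P_\eps)\bar U_0\|_\tau+\|P_\eps\bar\cR\|_\tau\lesssim\sum_{k\in\Z^3}\eps|k|\,\omega_0(k)\big(\|\widehat{\bar U_0}(k)\|+\|\widehat{\bar\cR}(k)\|\big)\lesssim\eps .
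\]
Whenever Proposition~\ref{prop:steady} applies, we conclude from \eqref{eq:stab} that
\begin{equation}\label{eq:cons}
\|\Us-\bar U\|_\tau\lesssim\eps+\||k|Z\|_\tau+\|b-\bar b\|_\tau .
\end{equation}

\subsection{Main estimate on the unsteady remainder}

On $\Lambda$ we have $|k|\le1/\eps$, so $\omega_0(k)\le4\eps^{-2}\exp(\frac12\eps^{-1/s})$. For small $\eps$, Assumption~\ref{B} therefore implies
\begin{equation}\label{eq:init}
\|(1+|k|)Z(0)\|_0+\|(1+|k|)(b-\bar b)(0)\|_0\le\eps .
\end{equation}
For $\kappa>0$, the initial field $U(0)$ solves the steady problem with $\kappa$ and $G$ replaced by zero. Hence $\|\Ur(0)\|_0\le2K_1$. For $\kappa=0$ we have $\Ur=0$ at all times.

Enlarge $C_0$ so that $\|\sA_q\|\le C_0$ on $\cO$, and put $K_2^2=8C_0K_1^2/c_0$. By \eqref{eq:q}, we can fix $\rho_1>0$ such that $\||k|Z\|_\tau\le\rho_1$ implies $\|q-\bar q\|_\tau\le\rho/2$ for small $\eps$. From now on, quantities at time $t$ are measured with the weight $\omega_t$. We set
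\[
\sigma(t)=2\eps+\int_0^t\|f(\tau)\|_\tau\,d\tau,\qquad e(t)=\|\kappa\eps\,\partial_t\Ur\|_{t,\sH^0}+\|\Ur\|_{t,\sH^2}.
\]
By \eqref{eq:init}, $\eps+\|b-\bar b\|_t\le\sigma(t)$.

\begin{proposition}\label{prop:rem}
Let $\kappa$ and $\eps$ be small. Consider a strong solution on $[0,T_*)\subset[0,T]$ such that
\begin{equation}\label{eq:boot}
\||k|Z\|_t<\rho_1,\qquad\|b-\bar b\|_t<1,\qquad\|\Ur\|_t<K_2 .
\end{equation}
Then, on this interval,
\begin{align}
\|f\|_t&\lesssim\sigma(t)+\||k|Z\|_t+e(t)\quad\text{for a.e. }t,\label{eq:force}\\
\|\Ur\|_t^2&\le\tfrac12K_2^2e^{-ct/(\kappa\eps)}+C\sigma(t)^2,\label{eq:rem1}\\
\int_0^te&\lesssim\eps+\int_0^t\sigma .\label{eq:rem2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1 -- The force.} Apply \eqref{eq:stab} with the fixed weight $\omega_t$ at two nearby times. This shows that $\Us$ is absolutely continuous, with $\|\partial_t\Us\|_t\lesssim\|\dot q\|_t+\|\dot b\|_t$. By \eqref{eq:q},
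\begin{equation}\label{eq:dUs}
\|\eps\dot q\|_t+\|\eps\partial_t\Us\|_t\lesssim\sigma+\eps\|f\|_t .
\end{equation}
The glued field of $\Us$ is $H^2$ outside the balls. Indeed, its convection term is in $L^{3/2}$, so the field is in $W^{2,3/2}$, and the convection term is then in $L^2$. Thus $e$ is locally square integrable on $[0,T_*)$.

Subtract the last equations of \eqref{eq:limitcell} and \eqref{eq:microcell}. By \eqref{eq:lip}, \eqref{eq:q}, \eqref{eq:cons} and \eqref{eq:dUs},
\[
\|f\|_t\lesssim\sigma+\||k|Z\|_t+e+\eps\|f\|_t .
\]
This gives \eqref{eq:force} for small $\eps$. If $\kappa=0$, the proof is complete.

\emph{Step 2 -- The equation for the remainder.} Subtract the steady problem from \eqref{eq:microcell}. For all $\Phi\in\mathcal H_\eps$,
\[
\sum_y\big(\sM_q\kappa\eps\,\partial_t\Ur+\sS_q\Ur-h,\Phi\big)=0,
\]
where
\[
h=-\kappa\big(\sM_q\eps\partial_t\Us+\sC_q[\eps\dot q]U+\sN_q(0,\Ur,U)+\sN_q(V,\Us,\Ur)\big).
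\]
By density, the identity holds for $\Phi$ in the closure of $\mathcal H_\eps$ in $L^2(\sH^0)$. We estimate the last two terms of $h$ with $\Ur$ in $\sH^2$ and the other field in $\sH^1$. Then \eqref{eq:boot}, \eqref{eq:force} and \eqref{eq:dUs} give
\[
\|h\|_{t,\sH^0}\le C\kappa(\sigma+e).
\]

The multiplier $\omega_t$ is self-adjoint and is a real linear combination of lattice translations. It therefore preserves $\mathcal H_\eps$ and the $H^2$ regularity of glued fields. Put $\tilde U=\omega_t\Ur$ and $W=\omega_t\kappa\eps\,\partial_t\Ur$. Replacing $\Phi$ by $\omega_t\Phi$ and using \eqref{eq:comm}, we obtain
\begin{equation}\label{eq:conj}
\sum_y(\sM_qW+\sS_q\tilde U-\tilde h,\Phi)=0,\qquad\|\tilde h\|_{L^2}\le\vartheta e+C\kappa(\sigma+e).
\end{equation}

\emph{Step 3 -- The energy estimate.} Apply \eqref{eq:H2} to $\tilde U$. This gives
\begin{equation}\label{eq:ell}
e\le C_1(\|W\|_{L^2}+\|\tilde h\|_{L^2}),
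\end{equation}
where $C_1$ depends only on $a$ and $\cK$. Let $\cE$ be the mean over $y$ of $\langle\sA_q\tilde U,\tilde U\rangle$. Then
\[
c_0\|\Ur\|_t^2\le\cE\le C_0\|\Ur\|^2_t\le C_0e^2 .
\]
In \eqref{eq:conj} take
\[
\Phi=W=\kappa\eps\,\partial_t\tilde U+\kappa\eps\eta|k|^{1/s}\tilde U .
\]
On $\Lambda$ we have $\eps\eta|k|^{1/s}\le1$. Also $\sup_y\|\eps\partial_t\sA_q\|\lesssim1$, by \eqref{eq:q} and \eqref{eq:boot}. Since $\sA_q$ is symmetric, we get
\[
c_0\|W\|_{L^2}^2+\tfrac12\kappa\eps\,\cE'\le\|\tilde h\|_{L^2}\|W\|_{L^2}+C\kappa e^2 .
\]
Together with \eqref{eq:ell}, this yields
\[
\kappa\eps\,\cE'+\frac{c_0}{2C_1^2}e^2\le(c_0+c_0^{-1})\|\tilde h\|_{L^2}^2+C\kappa e^2 .
\]
The number $\vartheta$ is chosen so that $2(c_0+c_0^{-1})\vartheta^2\le c_0/(8C_1^2)$. This condition involves only $a$ and $\cK$. For small $\kappa$ we conclude that
\begin{equation}\label{eq:ode}
\kappa\eps\,\cE'+c_1e^2\le C\sigma^2,\qquad c_1=\frac{c_0}{4C_1^2}.
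\end{equation}

\emph{Step 4 -- Conclusion.} We have $\cE\le C_0e^2$ and $\cE(0)\le4C_0K_1^2$, and $\sigma$ is nondecreasing. So \eqref{eq:rem1} follows from \eqref{eq:ode}.

For \eqref{eq:rem2}, let $c_2=c_1/(2C_0)$ and $\phi(t)=\exp(-c_2t/(\kappa\eps))+\sigma(t)$. Then $\kappa\eps(1/\phi)'\le c_2/\phi$. Divide \eqref{eq:ode} by $\phi$ and integrate by parts:
\[
c_1\int_0^t\frac{e^2}\phi\le\kappa\eps\,\cE(0)+c_2C_0\int_0^t\frac{e^2}\phi+C\int_0^t\sigma .
\]
The middle term is absorbed by the left side. Since $2e\le e^2/\phi+\phi$, we obtain \eqref{eq:rem2}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

The decay of the weight in time pays for the derivative lost in \eqref{eq:force}. Put $\mathfrak k(\tau)=\tau\sup_k|k|\exp(-\eta\tau|k|^{1/s})$. Then
\begin{equation}\label{eq:duh}
\Big\||k|\int_0^t(t-\tau)f(\tau)\,d\tau\Big\|_t\le\int_0^t\mathfrak k(t-\tau)\|f(\tau)\|_\tau\,d\tau,\qquad\mathfrak k(\tau)\lesssim\tau^{1-s}.
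\end{equation}
This bound on $\mathfrak k$ is integrable because $s<2$. On $\Lambda$ we also have $\mathfrak k(\tau)\le\tau/\eps$. The two bounds together give $\sup_{\tau\le T}\mathfrak k(\tau)\lesssim\eps^{1/s-1}$.

\subsection{Convergence of the particles: Proof of Theorem~\ref{th:part}}

By \eqref{eq:init} and Appendix~\ref{app}, there is a unique strong solution for a short time, and it satisfies \eqref{eq:boot}. Let $[0,T_*)\subset[0,T]$ be the largest interval on which both statements remain true.

The function $\ddot Z$ is the first component of $f$. So \eqref{eq:init} and \eqref{eq:duh} give
\begin{equation}\label{eq:Z}
\||k|Z\|_t\le(1+T)\eps+\int_0^t\mathfrak k(t-\tau)\|f(\tau)\|_\tau\,d\tau .
\end{equation}
By Fubini's theorem, $\int_0^t\||k|Z(\tau)\|_\tau\,d\tau\lesssim\eps+\int_0^t\mathfrak k(t-\tau)\sigma(\tau)\,d\tau$. Integrating \eqref{eq:force} in time and using \eqref{eq:rem2}, we obtain
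\[
\sigma(t)\lesssim\eps+\int_0^t\big(1+(t-\tau)^{1-s}\big)\sigma(\tau)\,d\tau .
\]
Gr\"onwall's lemma for weakly singular kernels \cite[Lemma 7.1.1]{Hen} gives $\sigma\lesssim\eps$ on $[0,T_*)$. With \eqref{eq:Z} and \eqref{eq:rem1}, it follows that
\begin{equation}\label{eq:final}
\begin{gathered}
\|Z\|_t+\|b-\bar b\|_t\lesssim\eps,\qquad\||k|Z\|_t\lesssim\eps^{1/s},\\
\|\Ur\|_t^2\le\tfrac12K_2^2e^{-ct/(\kappa\eps)}+C\eps^2 .
\end{gathered}
\end{equation}

For small $\eps$, these bounds improve all three inequalities in \eqref{eq:boot} by a fixed margin. They also keep $u^\eps$ bounded in $H^1$ and keep $q$ in a compact subset of $\cO$. By Appendix~\ref{app}, the solution extends to $T_*$, and beyond it if $T_*<T$. Hence $T_*=T$. The estimate of the theorem follows from \eqref{eq:final} and \eqref{eq:alg}.\qed

\subsection{Convergence of the gas: Proof of Theorem~\ref{th:gas}}

For $t\le T$ we have $\||k|Z\|_{T+1}\lesssim\|Z\|_t\lesssim\eps$. Use \eqref{eq:q} and \eqref{eq:cons} with $\tau=T+1$, and then \eqref{eq:final} and \eqref{eq:alg}. After decreasing $c$, we get
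\[
\max_y|q-\bar q|\lesssim\eps,\qquad\max_y\|U-\bar U\|_{\sH^1}\lesssim\delta(t).
\]
The maps $\psi_q$ and $\psi_{\bar q}$ coincide on $B_{r'}$, so the second estimate of the theorem follows.

By \eqref{eq:mean}, the integral of $u^\eps$ over the gas in the cell $X_y+\eps Q_{q(y)}$ equals
\[
\eps^3\Big(\int_Q\nabla\psi_q\,U-|B_a|V_y\Big)=\eps^3\big(J(\partial_tY+\cJ)-|B_a|\partial_tY+O(\delta(t))\big).
\]
The main term is $\eps^3J\,(\alpha_fu)\circ Y$. The cell lies within $C\eps$ of $Y(t,y)$, and $|u^\eps|$ has bounded mean over it. So the sum over $y$, tested against $\varphi$, is a Riemann sum for $\int\alpha_fu\cdot\varphi$ up to an error $C\delta(t)\|\varphi\|_{W^{1,\infty}}$. This proves the first estimate.\qed

\subsection{Existence for the limit system: Proof of Proposition~\ref{prop:exist}}

Let $F^\circ=\nabla Y^\circ$ and $b^\circ=(V^\circ,\Omega^\circ)$. Let $\cK\subset\mathcal A$ be a compact neighbourhood of the range of $F^\circ$. We use Proposition~\ref{prop:steady} with $\eps=0$, $\bar q=q[F^\circ]$, the weights for $T=1$, and $M_1=1+\|b^\circ\|_0$. The map
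\[
\mathcal F(q,b)=\gamma-\mu^{-1}\sL_q^*\cR\big(q,b,\mathcal U_0(q,b)\big)
\]
is Lipschitz and bounded by some $K_3$ in each norm $\|\cdot\|_\tau$, uniformly in $\tau$ and in small $\kappa$.

Consider the real functions $f=(f_1,f_2)$ on $[0,T_0]$ that are continuous for the weakest norm $\|\cdot\|_2$ and satisfy $\sup_t\|f(t)\|_t\le K_3$. They form a complete metric space for the distance $\sup_t\|f(t)-f'(t)\|_t$. Given such an $f$, set
\[
b=b^\circ+\int_0^tf,\qquad Y=Y^\circ+tV^\circ+\int_0^t(t-\tau)f_1(\tau)\,d\tau,\qquad q=(\nabla Y\,j,F^\circ)_j .
\]
By \eqref{eq:duh}, $\|q-\bar q\|_t+\|b-b^\circ\|_t\le CT_0^{2-s}$, and the map $f\mapsto(q,b)$ has Lipschitz constant $CT_0^{2-s}$. Hence $f\mapsto\mathcal F(q,b)$ is a contraction for a small $T_0$ that does not depend on $\kappa$. For small $T_0$ we also have $\nabla Y\in\cK$.

Apply Lemma~\ref{lem:ident} to the fixed point. In its notation, $e\cdot\nabla\pi_0=-\langle\cR,\Phi_e\rangle$. So $E=G-F^{-T}\nabla\pi_0$ is continuous and Gevrey, uniformly in $\kappa$. For small $\kappa$, the cell flow is then the unique one given by Lemma~\ref{lem:cell}. Thus \eqref{eq:limit} holds.\qed

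\subsection{Instability: Proof of Proposition~\ref{prop:unstable}}

Let $\mathcal M(F)=\mathsf K(F)/\det F$. By frame indifference and cubic symmetry, $\mathcal M(I)=m_0I$ with $m_0>0$. For the same reasons, the differential at $I$ has the form
\[
\mathcal M'[H]=\beta_1(\operatorname{tr}H)I+\tfrac12\beta_2(H+H^T)+\beta_3\operatorname{diag}(H_{11},H_{22},H_{33}).
\]
By scaling, $\mathcal M(\theta I)=\theta^{-1}m_0(a/\theta)I$. So $m_0$ is analytic in $a\in(0,\frac12)$, and $\mathcal M'[I]=-\frac d{da}(am_0)I$. Hasimoto's expansion \cite{Has} states that $6\pi am_0=1-c_*a+O(a^3)$ with $c_*\approx2.837$. Hence $am_0$ is not constant, and $\mathcal M'\ne0$ outside a discrete set of values of $a$.

For $\kappa=0$ the spin decouples, by the symmetry $x\mapsto-x$ of the cell. Perturb $Y$ by $Z(t)e^{2\pi ik\cdot y}$, and put $\nu=k/|k|$ and $G^\perp=G-(G\cdot\nu)\nu$. The perturbation of $E$ is parallel to $\nu$. We eliminate it by the constraint $\dive_x(v+\mathcal M\,JE)=0$ and obtain
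\[
m\ddot Z+m_0^{-1}(\nu\cdot\dot Z)\nu=2\pi i|k|\,\mathsf B_\nu Z,\qquad\mathsf B_\nu Z=(\nu\cdot Z)G^\perp-m_0^{-1}\big(\nu\cdot\mathcal M'[Z\otimes\nu]G\big)\nu .
\]
If $G^\perp\ne0$, the plane spanned by $\nu$ and $G^\perp$ is invariant under $\mathsf B_\nu$. The characteristic polynomial on this plane is $x^2+t_1x+t_2$, where
\[
m_0t_1=(\beta_1+\beta_2)\,\nu\cdot G+\beta_3\sum_i\nu_i^3G_i,\qquad m_0t_2=\nu\cdot\mathcal M'[G^\perp\otimes\nu]G .
\]
Suppose that $t_1=0$ for all $\nu$. Then $\beta_3=\beta_1+\beta_2=0$. Since $\mathcal M'\neq0$, we get $m_0t_2=\frac12\beta_2|G^\perp|^2\ne0$. In either case, $\mathsf B_\nu$ has a nonzero eigenvalue $x$ for some $\nu$ parallel to an integer vector.

The matrix $\mathsf B_\nu$ is real. Replacing $x$ by $\bar x$ if necessary, we may assume that $ix\notin(-\infty,0]$. As $|k|\to\infty$ in the direction $\nu$, the equation for $Z$ has an exponent $\lambda_k\sim(2\pi i|k|x/m)^{1/2}$, where the square root has positive real part.\qed

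\appendix

\section{Well-posedness of the fluid-particle system}\label{app}

Fix $\eps$ and $\kappa$. We show that \eqref{eq:micro} has a unique local strong solution for compatible $H^1$ data, as long as $q$ lies in a compact subset of $\cO$. The existence time depends only on this subset, on the $H^1$ norm of the data, and on $\eps$ and $\kappa$. The argument is the standard one; see \cite{Tak}. If $\kappa=0$, the system is an ordinary differential equation with locally Lipschitz right side. So let $\kappa>0$.

Let $\mathcal V$ be the space of divergence-free fields in $H^1(\T^3)$ that are rigid on each ball $y+\eps B_r$. Let $\mathcal W$ be its closure in $L^2$, and let $\mathcal D\subset\mathcal V$ consist of the fields that are $H^2$ outside the balls. For each configuration, the total kinetic energy defines an equivalent scalar product on $\mathcal W$. With respect to it, the closed form $\sum_y\langle\sA_qU,\Phi\rangle$ on $\mathcal V$ defines a nonnegative self-adjoint operator $\mathbb A_q$. By Stokes regularity its domain is $\mathcal D$. Integration by parts shows that $q\mapsto\mathbb A_q\in\mathcal L(\mathcal D,\mathcal W)$ is Lipschitz.

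System \eqref{eq:microcell} takes the form
\[
\dot U+\mathbb A_{q(0)}U=(\mathbb A_{q(0)}-\mathbb A_q)U+\mathbb F(t,X,U),\qquad\dot X=V .
\]
Here $\mathbb F$ is a polynomial of degree two in $U$, with coefficients that are Lipschitz in $X$. Its linear part is bounded from $\mathcal V$ to $\mathcal W$. Its bilinear part is bounded in $\mathcal W$ by $C\|U\|_{\mathcal V}\|U'\|_{\mathcal V}^{1/2}\|U'\|_{\mathcal D}^{1/2}$.

By the spectral theorem, the linear equation $\dot U+\mathbb A_{q(0)}U=h$, with $U(0)\in\mathcal V$ and $h\in L^2(0,\tau;\mathcal W)$, has a unique solution in
\[
\mathbb E_\tau=H^1(0,\tau;\mathcal W)\cap L^2(0,\tau;\mathcal D)\cap C([0,\tau];\mathcal V).
\]
The bounds are uniform for $\tau\le1$. On a ball of $\mathbb E_\tau$ we have $q-q(0)=O(\tau)$. So the right side of the nonlinear equation has norm and Lipschitz constant $O(\tau^{1/4})$ in $L^2(0,\tau;\mathcal W)$. The contraction principle gives a solution for small $\tau$. Any strong solution with the same data belongs to $\mathbb E_\tau$ after pull-back, for small $\tau$, and therefore coincides with it.

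\begin{thebibliography}{99}\small
\bibitem{AJ} T.~B. Anderson and R. Jackson, A fluid mechanical description of fluidized beds, \emph{Ind. Eng. Chem. Fundam.} 6 (1967).
\bibitem{BFRZ} M. Bravin, E. Feireisl, A. Roy and A. Zarnescu, On the impact of clusters of rigid balls on the motion of a viscous fluid, arXiv:2607.16470.
\bibitem{CL} R.~E. Caflisch and J.~S. Lowengrub, Convergence of the vortex method for vortex sheets, \emph{SIAM J. Numer. Anal.} 26 (1989).
\bibitem{CDG} D. Cioranescu, A. Damlamian and G. Griso, The periodic unfolding method in homogenization, \emph{SIAM J. Math. Anal.} 40 (2008).
\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973).
\bibitem{Cro} J.~M. Crowley, Viscosity-induced instability of a one-dimensional lattice of falling spheres, \emph{J. Fluid Mech.} 45 (1971).
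\bibitem{DGR} L. Desvillettes, F. Golse and V. Ricci, The mean-field limit for solid particles in a Navier--Stokes flow, \emph{J. Stat. Phys.} 131 (2008).
\bibitem{DM} L. Desvillettes and J. Mathiaud, Some aspects of the asymptotics leading from gas-particles equations towards multiphase flows equations, \emph{J. Stat. Phys.} 141 (2010).
\bibitem{Duk} J.~K. Dukowicz, A particle-fluid numerical model for liquid sprays, \emph{J. Comput. Phys.} 35 (1980).
\bibitem{EHK} L. Ertzbischoff and D. Han-Kwan, On well-posedness for thick spray equations, arXiv:2303.09467.
\bibitem{FLR} F. Flandoli, M. Leocata and C. Ricci, The Navier--Stokes--Vlasov--Fokker--Planck system as a scaling limit of particles in a fluid, \emph{J. Math. Fluid Mech.} 23 (2021).
\bibitem{FT} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989).
\bibitem{Gal} G.~P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.
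\bibitem{GOPR} L. Gouden\`ege, C. Olivera, G. Planas and A. Richard, Quantitative approximation of the Vlasov(--Fokker--Planck)--Navier--Stokes system by stochastic particle systems, arXiv:2604.18871.
\bibitem{Has} H. Hasimoto, On the periodic fundamental solutions of the Stokes equations and their application to viscous flow past a cubic array of spheres, \emph{J. Fluid Mech.} 5 (1959).
\bibitem{Hen} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{HMSe} M. Hillairet, H. Mathis and N. Seguin, Analysis of compressible bubbly flows. Part II: Derivation of a macroscopic model, arXiv:2203.14602.
\bibitem{HMS} R.~M. H\"ofer, A. Mecherbet and R. Schubert, Derivation of the monokinetic Vlasov--Stokes equations, arXiv:2511.14612.
\bibitem{HS} R.~M. H\"ofer and R. Schubert, Sedimentation of particles with very small inertia II, arXiv:2311.01891.
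\bibitem{MPM} E. Maru\v si\'c-Paloka and A. Mikeli\'c, The derivation of a nonlinear filtration law including the inertia effects via homogenization, \emph{Nonlinear Anal.} 42 (2000).
\bibitem{ORo} P.~J. O'Rourke, \emph{Collective Drop Effects on Vaporizing Liquid Sprays}, PhD thesis, Princeton University, 1981.
\bibitem{Tak} T. Takahashi, Analysis of strong solutions for the equations modeling the motion of a rigid-fluid system in a bounded domain, \emph{Adv. Differential Equations} 8 (2003).
\bibitem{Tar} L. Tartar, Incompressible fluid flow in a porous medium: convergence of the homogenization process, appendix to E. Sanchez-Palencia, \emph{Non-Homogeneous Media and Vibration Theory}, Springer, 1980.
\bibitem{WP1} D. Wiedemann and M.~A. Peter, Homogenisation of the Stokes equations for evolving microstructure, arXiv:2109.05997.
\bibitem{WP2} D. Wiedemann and M.~A. Peter, A Darcy law with memory by homogenisation for evolving microstructure, arXiv:2403.08166.
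\end{thebibliography}

\end{document}
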